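\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\rE}{\mathrm E}
\newcommand{\rP}{\mathrm P}
\newcommand{\w}{\mathsf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Leb}{\mathrm{Leb}}

\title{Local genetic drift in the plane\\ from intrinsically varying population size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a planar stepping stone model with $\Lambda$-Fleming-Viot reproduction, in which births and deaths balance only on average and individuals compete within their own deme. At constant population size, such models have deterministic diffusive limits, because planar lineages do not meet. We prove that size fluctuations of a critical strength lead instead to a universal random limit: a measure-valued Markov process on $\R^2$ in which genetic drift and density regulation both act at range zero. Its ancestral lineages are continuous paths in an environment given by the critical stochastic heat flow, and they merge on first contact. Types segregate and the genealogy has no dust. Competition keeps the mean density bounded, and for large growth rates the density has a non-trivial equilibrium.
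\end{abstract}

\section{Introduction}

\paragraph{Drift and regulation in the plane}
Continuum models of population genetics face two classical obstacles in dimension two. The first is ecological: a population of independently reproducing individuals clumps and dies out locally. This is Felsenstein's ``pain in the torus'' \cite{Fel75}. The second is genetic: planar Brownian motions do not meet, so Brownian lineages cannot coalesce through a local mechanism.

The standard remedies keep a positive interaction range. The spatial $\Lambda$-Fleming-Viot process \cite{BEV10} merges lineages within discs, and the regulated superprocesses of \cite{Eth04,EKLRT} measure crowding through a kernel. In the former model, genetic drift disappears when the range is scaled away. Berestycki, Etheridge and V\'eber \cite{BEV13} proved that, for events of fixed radius, the diffusive limit on the line is dual to coalescing Brownian motions, whereas in the plane it is the deterministic heat equation. Randomness survives in the plane for heavy-tailed radii \cite{BEV13}, for rare types \cite{CE18}, or in the form of small Gaussian fluctuations \cite{For22}. In all of these limit theorems the population density is constant.

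\paragraph{Critically varying population size}
Kern and Wiederhold \cite{KW23}, motivated by a spatial model of Etheridge and Kurtz \cite[Section 4.2]{EK19}, studied a $\Lambda$-Fleming-Viot model in which the mass born in an event need not equal the mass that dies. The population size then varies \emph{intrinsically}, through the same events that merge lineages. Their model has no spatial structure, and its genealogy contains dust. In space, density fluctuations form a random environment for the lineages. In the regimes understood so far this environment averages out, see for instance the central limit theorem of \cite{BCD16}.

We show that intrinsic fluctuations can remove the genetic obstacle altogether. Lineages are attracted to crowded demes, and therefore to each other. At a critical strength of the fluctuations, this attraction makes them meet in the continuum limit, and they merge as soon as they do. Competition within single demes also survives in the limit, where it sustains an equilibrium. The result is a planar counterpart of the one-dimensional limit in \cite{BEV13}, with a regulated random density in place of a constant one.

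The link is the critical two-dimensional stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ23}, which describes our total density in the absence of competition. Clark and Mian \cite{CM24} constructed the associated continuum polymer measure and studied intersection times of its paths. Our contribution consists of the types, the coalescing genealogy and the non-linear regulation, none of which is part of that linear theory.

\paragraph{Outline}
Section~\ref{sec:model} defines the model, states the results and discusses them. Section~\ref{sec:linear} collects estimates for the model without competition. In Section~\ref{sec:size} we prove convergence of the density and of a single lineage. Section~\ref{sec:gen} treats the genealogy and the types, and Section~\ref{sec:eq} the equilibrium.

\section{Model and main results}\label{sec:model}

\subsection{The stepping stone model with varying size}

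Fix a compact metric type space $\K$, a growth rate $r\in\R$, a competition strength $c\ge0$ and a parameter $\theta\in\R$. Let $q_n$ be the transition function of simple random walk on $\mathbb Z^2$ and $P$ its transition operator. Because of periodicity, generation $n$ lives on $\LL_n=\{x\in\mathbb Z^2:x_1+x_2\equiv n \bmod 2\}$. We write $g_m=q_{2m}(0)=1/(\pi m)+O(m^{-2})$ and $R_N=\sum_{m=1}^Ng_m$.

\begin{defin}[Events]\label{def:events}
An \emph{event} is a pair $(z_d,z_b)\in[0,1]\times[0,\infty)$ other than $(1,0)$. Its \emph{growth factor} is $W=1-z_d+z_b$ and its \emph{effective impact} is $\bar z=z_b/W$. A sequence $(\Pi_N)$ of laws of events is \emph{critical} if the following hold.
\begin{enumerate}
\item Under $\Pi_N$, $W$ has the law of $e^{\beta_N\omega}/\E[e^{\beta_N\omega}]$, where $0<\beta_N\to0$. Here $\omega$ has a fixed law with mean $0$, variance $1$ and $\E[e^{\beta\omega}]<\infty$ for small $\beta>0$.
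\item The variance $\sigma^2=\sigma_N^2$ of $W$ satisfies
\begin{equation}\label{eq:crit}
\sigma^2R_N=1+\frac{\theta+o(1)}{\log N}.
\end{equation}
\end{enumerate}
\end{defin}

The identity $\E W=1$ is the balance condition of \cite{KW23}. In the simplest example $z_d=\sigma$, and $z_b$ equals $0$ or $2\sigma$ with equal probability. In general $z_b\ge(W-1)^+$ and $\sigma\sim\beta_N$, so Fatou's lemma gives an $\alpha\in(0,1)$ with
\begin{equation}\label{eq:alpha}
\E[z_b^2]\ge\alpha\sigma^2\qquad\text{for large }N.
\end{equation}

\begin{defin}[The model]
Put $a=c\sigma^2/N$. The state of deme $x\in\LL_n$ is a finite measure $\nu_n(x)$ on $\K$, with total mass $u_n(x)$. A generation begins with competition and migration:
\[
\tilde\nu_n(x)=\frac14\sum_{y\sim x}\frac{e^{r/N}\,\nu_{n-1}(y)}{1+a\,u_{n-1}(y)},\qquad \tilde u_n(x)=\tilde\nu_n(x)(\K).
\]
Each deme then independently draws an event from $\Pi_N$ and a parental type $\kappa$ from $\tilde\nu_n(x)/\tilde u_n(x)$, and
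\[
\nu_n(x)=(1-z_d)\,\tilde\nu_n(x)+z_b\,\tilde u_n(x)\,\delta_\kappa .
\]
\end{defin}

The density depends only on the events, through
\begin{equation}\label{eq:u}
u_n(x)=e^{r/N}W_n(x)\,P\Big[\frac{u_{n-1}}{1+a\,u_{n-1}}\Big](x).
\end{equation}
We rescale diffusively and set
\[
X^N_t=\frac2N\sum_{x\in\LL_{\lfloor Nt\rfloor}}\delta_{x/\sqrt N}\otimes\nu_{\lfloor Nt\rfloor}(x),\qquad U^N_t=X_t^N(\,\cdot\times\K).
\]
\emph{Throughout, $(\Pi_N)$ is critical, the initial states are deterministic with $\sup_{N,x}u_0(x)<\infty$, and $X_0^N\to X_0$ vaguely.}

Given the events, the lineages of a sample are traced backwards as follows. A lineage in deme $x$ of generation $n\ge1$ is \emph{marked} with probability $\bar z_n(x)$, independently of the others, and marked lineages in the same deme merge. Each remaining lineage then moves independently to a neighbour $y$, chosen with weight $u_{n-1}(y)/(1+au_{n-1}(y))$. In generation $0$, each remaining lineage draws an independent type from its deme.

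After rescaling and linear interpolation, an individual sampled at time $t$ has a type and a lineage $(\kappa,\xi)\in\mathcal C_t=\K\times C([0,t],\R^2)$. Let $\mathsf m_{ij}$ be the rescaled forward time at which lineages $i$ and $j$ merge, with $\mathsf m_{ij}=-1$ if they do not. For $\mathbf t=(t_1,\dots,t_k)\in(0,\infty)^k$, we integrate the conditional law of $((\kappa^i,\xi^i)_i,(\mathsf m_{ij})_{i<j})$ over the sampling positions against $U^N_{t_1}\otimes\dots\otimes U^N_{t_k}$. This gives a random measure $G^N_{\mathbf t}$, the \emph{genealogy measure}. For $k=1$ we call it $H^N_t$.

On these spaces, vague convergence refers to bounded continuous test functions which vanish unless all sampling positions lie in a bounded set.

\subsection{Main results}

\paragraph{Properties of the model}

\begin{theorem}[Scaling limit]\label{th:limit}
The pair $(X^N,H^N)$ converges in finite-dimensional distributions to a limit $(X,H)$, whose law depends only on $\theta$, $r$, $c$ and $X_0$. The process $X$ is Markov.
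\end{theorem}

We write $U_t$ for the spatial marginal of $X_t$. Without competition its mean grows like $e^{rt}$. Although competition acts only within demes, it regulates the limit.

\begin{theorem}[Equilibrium]\label{th:eq}
Let $c>0$. There is a constant $\bar u=\bar u(\theta,r,c)\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item For every initial condition, $\E U_t\le\bar u\,\Leb$ for all large $t$.
\item If $U_0\ge\bar u\,\Leb$, then $(U_{t+s})_{s\ge0}$ converges in finite-dimensional distributions as $t\to\infty$. The limit $U^*$ is stationary in space and time, and its law does not depend on $U_0$.
\item There is $r_0=r_0(\theta)<\infty$ such that $\PP(U_0^*\neq0)>0$ whenever $r\ge r_0$.
\end{enumerate}
\end{theorem}

\paragraph{Genealogy and duality}
Given $(\kappa^j,p^j)\in\mathcal C_{t_j}$ for $j\le k$, we define lineages that \emph{merge on first contact} recursively. Lineage $j$ follows $p^j$ backwards in time until it meets one of the lineages $1,\dots,j-1$. From then on it follows that lineage, and it takes its type. If there is no such meeting, it remains $(\kappa^j,p^j)$. We let $\mathsf m_{ij}$ be the largest time at which lineages $i$ and $j$ coincide, or $-1$ if there is none.

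\begin{theorem}[Genealogy]\label{th:gen}
Jointly with the convergence in Theorem~\ref{th:limit}, $G^N_{\mathbf t}$ converges in law to the image $G_{\mathbf t}$ of $H_{t_1}\otimes\dots\otimes H_{t_k}$ under merging on first contact. For $f_i\in C_c(\R^2\times\K)$,
\begin{equation}\label{eq:dual}
\E\Big[\prod_{i=1}^kX_{t_i}(f_i)\,\Big|\,H\Big]=\int\prod_{i=1}^kf_i(\xi^i_{t_i},\kappa^i)\,dG_{\mathbf t}.
\end{equation}
\end{theorem}

Contacts do occur. In fact, every lineage immediately joins a family of positive mass.

\begin{theorem}[Segregation and absence of dust]\label{th:dust}
Let $U_0\ne0$ and $t>0$.
\begin{enumerate}
\item $U_t$ is non-zero with positive probability, and it is a.s.\ singular with respect to $\Leb$.
\item Almost surely, $X_t(dx,d\kappa)=U_t(dx)\,\delta_{\kappa_t(x)}(d\kappa)$ for a measurable map $\kappa_t:\R^2\to\K$.
\item Let $0\le v<t$ and $\varphi\in C_c(\R^2,[0,1])$. On $\{U_t(\varphi)>0\}$, draw an infinite i.i.d.\ sample from $\varphi(p_t)H_t/U_t(\varphi)$ and merge on first contact. Then the partition $\{i\sim j\iff\mathsf m_{ij}\ge v\}$ a.s.\ has no singletons.
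\end{enumerate}
\end{theorem}

Without competition, the probability of common ancestry is explicit. With Euler's constant $\gamma$, put
\begin{equation}\label{eq:k}
\upsilon(t)=\pi\int_0^\infty\frac{e^{(\theta-\gamma)s}\,t^s}{\Gamma(s+1)}\,ds,\qquad
k_t(z)=\int_0^t\frac{e^{-|z|^2/2s}}{\pi s}\,\upsilon(t-s)\,ds .
\end{equation}
The function $\upsilon$ is continuous, and $\upsilon(t)\sim\pi/\log(1/t)$ as $t\downarrow0$. The kernel $k_t$ is the covariance found in \cite{BC98}. It diverges logarithmically at the origin.

\begin{prop}[Identity by descent]\label{pr:ibd}\leavevmode
\begin{enumerate}
\item Let $c=0$ and $U_0=\Leb$. Under the mean measure $\E G_{t,t}$, two individuals sampled at $x$ and $y$ have merged with probability $k_t(x-y)/(1+k_t(x-y))$.
\item Instead of criticality, assume only that $\E W=1$ and $(\sigma^2R_N-1)\log N\to-\infty$. Then the restriction of $\E G^N_{t,t}$ to $\{\mathsf m_{12}\ne-1\}$ tends vaguely to zero.
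\end{enumerate}
\end{prop}

The first part is a formula of Wright--Mal\'ecot type that needs no small-scale cutoff. The second shows that weaker fluctuations, including constant size, produce no coalescence in the limit, whatever the impacts.

\subsection{Discussion}

Formally, the density solves
\[
\partial_tu=\tfrac14\Delta u+ru-c\sigma^2u^2+\sqrt2\,\sigma u\,\dot W,\qquad \sigma^2\sim\pi/\log N,
\]
with a space-time white noise $\dot W$. Both of the last two coefficients vanish. Their effects persist because $\E u^2$ is of order $\log N$. The renormalised square $\sigma^2u^2$ also appears in Nakashima's work \cite{Nak25}, as the quadratic variation of the linear flow.

Intrinsic variation enters through \eqref{eq:alpha}. Each meeting of two lineages multiplies their average weight by $\E W^2=1+\sigma^2$. If we forbid them to merge, the factor drops to
\begin{equation}\label{eq:nomerge}
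\E[W^2(1-\bar z^2)]=1+\sigma^2-\E[z_b^2]\le1+(1-\alpha)\sigma^2 .
\end{equation}
This is strictly subcritical. The attraction is therefore strong enough to bring lineages together only if they are allowed to merge. This explains why the limit has no separate parameter for genetic drift.

Our events differ from those of \cite{KW23} in that the offspring mass is proportional to the local density. We work in discrete space and time so that \cite{CSZ23} applies directly. The universality theorem of \cite{DHP26} suggests that other event mechanisms could be treated too. We do not decide whether the limiting genealogy comes down from infinity, nor do we identify the smallest growth rate that permits an equilibrium.

\section{The linear model}\label{sec:linear}

We fix a time horizon $T\ge1$. All estimates are for large $N$. Constants $C$ may depend on $T$, the model parameters and the test functions, but not on $N$ or on the small parameters $\delta,\eta,\eps$. We omit integer parts, since none of the approximations below changes when a generation $Nt$ is shifted by a bounded amount.

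\subsection{The stochastic heat flow}

Let $Z_n$ solve \eqref{eq:u} with $r=c=0$ and $Z_0\equiv1$. Then $u_n\le CZ_n$ for $n\le TN$. For a simple random walk $S$, put
\[
Z_{m,n}(x,y)=\rE\Big[\one_{S_n=y}\prod_{m<i<n}W_i(S_i)\,\Big|\,S_m=x\Big],\qquad
\cZ^N_{s,t}=\frac2N\sum_{x,y\in\LL_0}Z_{Ns,Nt}(x,y)\,\delta_{(x,y)/\sqrt N},
\]
where $Ns$ and $Nt$ are rounded down to even integers. We use three results of Caravenna, Sun and Zygouras.

\begin{theorem}\label{th:csz}\leavevmode
\begin{enumerate}
\item[(a)] \cite[Theorem 1.1]{CSZ23} The family $(\cZ^N_{s,t})$ converges in finite-dimensional distributions to the stochastic heat flow $(\cZ_{s,t})$, whose law depends only on $\theta$. The measure $\frac2N\sum_xZ_{Nt}(x)\delta_{x/\sqrt N}$ converges in law to $\cZ_t=\cZ_{0,t}(\R^2\times\cdot\,)$.
\item[(b)] \cite[Theorem 6.1]{CSZ23} For $n\le TN$ and $\varphi:\LL_{n+1}\to[0,\infty)$,
\[
\Big\|\frac1N\sum_x\varphi(x)\,PZ_n(x)\Big\|_{L^6(\PP)}\le C\Big(\frac1N\sum_x\big(\varphi(x)e^{|x|/(2\sqrt N)}\big)^{5/4}\Big)^{4/5}.
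\]
\item[(c)] \cite[Theorem 1.1]{CSZ25} For each $t>0$, the measure $\cZ_t$ is a.s.\ singular with respect to $\Leb$.
\end{enumerate}
\end{theorem}

The theorem cited in (b) bounds the centred $h$-th moment, $h\ge3$, of a partition function averaged against $\varphi$ and $\psi$ by $C\|\varphi/w\|_p^h\|\psi\|_\infty^h\|w\|_q^h$. Here $p,q\in(1,\infty)$ are conjugate and $\log w$ is Lipschitz. We have taken $h=6$, $p=5/4$, $\psi=1$ and $w=e^{-|x|/2}$, reversed time, and bounded the mean by H\"older's inequality. Lengths $n<TN$ follow from Jensen's inequality on averaging out the earliest generations.

\subsection{Pairs of paths}

Under $\rP_z$, let $D$ be the difference of two independent walks, started at $z\in\LL_0$. Its transition function satisfies $q_{2m}(z)\le\min(g_m,Cm^{-1}e^{-|z|^2/Cm})$. For a set $I$ of times, let $L(I)=\#\{m\in I:D_m=0\}$ and
\[
\w(I)=(1+\sigma^2)^{L(I)},\qquad \w'(I)=(1+(1-\alpha)\sigma^2)^{L(I)}.
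\]
We use the renewal expansion $\w(I)=\sum_{J\subseteq I}\prod_{m\in J}\sigma^2\one_{D_m=0}$ from \cite{CSZ19}, and call the elements of $J$ \emph{selected}. Put $V_n=\rE_0\w([1,n])$. Decomposing at the first or the last selected time gives
\begin{align}
K_n(z)&:=\rE_z\w([1,n])-1=\sum_{m=1}^nq_{2m}(z)\,\sigma^2V_{n-m},\label{eq:K}\\
\hat K_n(z)&:=\sigma^2\sum_{m=0}^{n-1}\rE_z[\w([1,m]);D_m=0]=(1+\sigma^2)K_{n-1}(z)+\sigma^2\one_{z=0}.\label{eq:Khat}
\end{align}
By time reversal,
\begin{equation}\label{eq:second}
\E[Z_n(x)Z_n(y)]=\rE_{x-y}\w([0,n-1])\le2\big(1+K_n(x-y)\big).
\end{equation}
The next lemma is standard, see \cite{CSZ19}. We include a short proof.

\begin{lemma}\label{le:second}
We have $\sigma^2V_{Nt}\to\upsilon(t)$ uniformly on $[0,T]$. The functions $K_{Nt}(\sqrt N\,\cdot)$ and $\hat K_{Nt}(\sqrt N\,\cdot)$, extended to be constant on lattice cells, converge to $k_t$ in $L^1\cap L^2(\R^2)$.
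\end{lemma}

\begin{proof}
We have $\sum_{m\ge1}g_me^{-\lambda m/N}=R_N-(\log\lambda+\gamma)/\pi+o(1)$. With $V_{-1}=0$ and $\lambda>e^{\theta-\gamma}$, it follows from \eqref{eq:crit} that
\[
\sigma^2\sum_{n\ge0}e^{-\lambda n/N}(V_n-V_{n-1})=\frac{\sigma^2}{1-\sigma^2\sum_{m\ge1}g_me^{-\lambda m/N}}\longrightarrow\frac{\pi}{\log\lambda+\gamma-\theta}.
\]
The limit is the Laplace transform of $d\upsilon$, which proves the first claim. By \eqref{eq:K} and the local limit theorem, the kernels converge pointwise off the origin. The Gaussian bound on $q_{2m}$ dominates them by $C(1+\log_+(1/|z|))e^{-|z|^2/C}$.
\end{proof}

\begin{lemma}\label{le:pairs}
Let $n\le TN$ and $0<\eta\le1/2$.
\begin{enumerate}
\item[(a)] For every interval $I$ of at most $\eta N$ times,
\[
\frac1N\sum_z\rE_z\big[\w([0,n])-\w([0,n]\setminus I)\big]\le C\eta\log(1/\eta).
\]
\item[(b)] $\sup_z\rE_z\big[\w'([0,\eta N])\,\w((\eta N,TN])\big]\le C_\eta$.
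\item[(c)] $\rE_z\w'([1,n])\le1+C\sigma^2\sum_{m=1}^nq_{2m}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The difference is the sum over selected sets that meet $I$, and $\sum_z\rP_z(D_m=0)=1$. Sets whose first element lies in $I$ contribute at most $|I|\sigma^2V_n\le C\eta N$. Any other set has consecutive elements $m<\min I$ and $m'\in I$. For given $m,m'$ these contribute at most $\sigma^2V_m\,g_{m'-m}\,\sigma^2V_n\le C/(m'-m)$. Summing over $m,m'$ gives the claim.

(b), (c) Let $y_0=1$ and $y_m=\sum_{k\ge1}((1-\alpha)\sigma^2)^kg^{*k}(m)$, where the convolution is over positive gaps. Since $(1-\alpha)\sigma^2R_{TN}\to1-\alpha$, we have $\sum_{m\le TN}y_m\le C$. Decomposing at the first selected time gives (c).

One of the $k$ gaps is at least $m/k$, so $g^{*k}(m)\le Ck^2R_{TN}^{k-1}/m$. Hence $y_m\le C\sigma^2/m$ for $1\le m\le TN$. Put $\ell=\eta N$, and decompose at the last selected time $m\le\ell$ and the first selected time $m'>\ell$. Using $q_{2m}(z)\le g_m$, the expectation in (b) is at most
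\[
2\sum_{m=0}^\ell y_m\Big(1+\sum_{\ell<m'\le TN}g_{m'-m}\,\sigma^2V_{TN}\Big)\le C\sum_{m=0}^\ell y_m\Big(1+\log\frac{TN}{\ell+1-m}\Big).
\]
For $m\le\ell/2$ use $\sum y_m\le C$, and for $m>\ell/2$ use $y_m\le C\sigma^2/\ell$.
\end{proof}

\subsection{The density seen from a lineage}

We use the size-biased description of the environment from \cite{Bir04}. Under $\Q_x$, the path $p$ is a simple random walk from $x\in\LL_0$. Given $p$, the events are independent, with law $W\Pi_N$ at the points $(i,p_i)$ and law $\Pi_N$ elsewhere. Suppose that $F\ge0$ depends on the path and the events up to generation $n$, and is invariant under their simultaneous translation. Then, for all $x\in\LL_0$ and $y\in\LL_n$,
\begin{equation}\label{eq:transport}
\Q_x[F]=\E\sum_{p:\,p_n=y}F\,4^{-n}\prod_{i=1}^nW_i(p_i).
\end{equation}

\begin{lemma}\label{le:spine}
For every interval $I\subseteq[0,TN)$ of $\ell\le N$ generations,
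\[
\Q_x\Big[\Big(\frac{\sigma^2}N\sum_{i\in I}Z_i(p_i)\Big)^2\Big]\le C(\ell/N)^{3/2}.
\]
In particular, $A^*=\frac{\sigma^2}N\sum_{i<TN}Z_i(p_i)$ is bounded in $L^2(\Q_x)$.
\end{lemma}

\begin{proof}
We compare the sum with the compensator of a local mass. Write $I=[m,n)$, and put
\[
h(x)=\frac1{\cosh(x_1/\sqrt\ell)\cosh(x_2/\sqrt\ell)},\qquad F_i(y)=\frac1N\sum_xZ_i(x)h(x-y).
\]
Jensen's inequality gives $Ph\ge e^{-1/\ell}h$. Condition on the whole path $p$. Then $W_{i+1}$ has mean $1+\sigma^2$ at $p_{i+1}$ and mean $1$ elsewhere. Also $PZ_i(p_{i+1})\ge Z_i(p_i)/4$. Thus $M_i=e^{(i-m)/\ell}F_i(p_n)$, $m\le i\le n$, is a non-negative submartingale, and its compensator at time $n$ is at least
\[
\frac{\sigma^2}{4N}\sum_{i\in I}Z_i(p_i)\,h(p_{i+1}-p_n).
\]
By the Garsia--Neveu inequality \cite[Chapter VI]{DM82}, the $L^4$ norm of the compensator of a non-negative submartingale is at most $4\|M_n\|_4$. All moments of $\max_{m\le i\le n}1/h(p_i-p_n)$ are bounded. By the Cauchy--Schwarz inequality, it suffices to show that $\Q_x[F_n(p_n)^4]\le C(\ell/N)^3$.

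By \eqref{eq:transport}, this moment equals $\E[Z_n(y)F_n(y)^4]$ for every $y\in\LL_n$. Fix $y_0\in\LL_n$ with $|y_0|\le1$, and average over $|y-y_0|\le2\sqrt\ell$. On this ball $F_n(y)\le CF_n(y_0)$, and the average of $Z_n$ is at most $C(N/\ell)F_n(y_0)$. The moment is therefore at most $C(N/\ell)\,\E[F_n(y_0)^5]$. Since $h\le e\,Ph$, Theorem~\ref{th:csz}(b) gives $\|F_n(y_0)\|_5\le C(\ell/N)^{4/5}$, which completes the proof.
\end{proof}

\section{The population size process}\label{sec:size}

To obtain the Markov property later, we work from an arbitrary starting time $s\in[0,T)$. Until the end of Section~\ref{ssec:conv} we assume that $X^N_s$ converges in law. This holds for $s=0$, and that case will then imply it for every $s$. Lineages are traced back only to generation $n_0=Ns$, where they draw their types. We redefine $\mathcal C_t$, $H^N_t$ and $G^N_{\mathbf t}$ accordingly for times in $(s,T]$.

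For a path $p=(p_{n_0},\dots,p_n)$ and a field $v\ge0$, put
\[
Y_n(d\kappa,\{p\})=\nu_{n_0}(p_{n_0})(d\kappa)\prod_{i=n_0+1}^n\frac{e^{r/N}W_i(p_i)}4,\qquad
A^v_n(p)=\sum_{i=n_0}^{n-1}\log\big(1+av_i(p_i)\big).
\]
Let $Y^N_t$ be the rescaled version of $\frac2NY_{Nt}$. By \eqref{eq:u}, we have $u_n(x)=Y_n(e^{-A^u_n};p_n=x)$, and $H^N_t=e^{-A^u_{Nt}}Y^N_t$.

Since $u_{n_0}\le CZ_{n_0}$, we have $Y_n(p_n=x)\le CZ_n(x)$. Moreover $\E Y_n(F)\le C\sum_x\Q_x[F]$ for every $F\ge0$ that depends on the path and the events up to generation $n$. H\"older's inequality and the Gaussian tails of the walk then give, for $0\le\varphi\in C_c(\R^2)$,
\begin{equation}\label{eq:holder}
\E\,Y^N_t\big(F\,\varphi(p_t)\big)\le C\sup_x\|F\|_{L^{4/3}(\Q_x)} .
\end{equation}

\subsection{Macroscopic quantities}

The family $\Omega^N=(X^N_s,(\cZ^N_{t,t'})_{s<t<t'})$ converges in finite-dimensional distributions, because the flows are independent of everything up to generation $n_0$.

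\begin{defin}
A sequence $\zeta^N$ of real random variables is \emph{macroscopic} if, for every $\eps>0$, there is a bounded continuous function $\Phi$ of finitely many coordinates such that
\[
\limsup_N\PP\big(|\zeta^N-\Phi(\Omega^N)|>\eps\big)\le\eps .
\]
A sequence of random measures is macroscopic if it is tight and its integrals against a separating family of test functions are macroscopic.
\end{defin}

Macroscopic sequences converge jointly in law, by completeness of the Prokhorov metric. The class is closed under approximation in probability, where $N\to\infty$ is taken first. It is also closed under continuous maps, by the Stone--Weierstrass theorem on compact sets. Squeezing between continuous functions extends this to maps that are a.s.\ continuous at the limit.

The next proof switches off the noise in thin time strips, a device also used in \cite{CSZ25}.

\begin{lemma}\label{le:Y}
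The sequence $Y^N_t$ is macroscopic.
\end{lemma}

\begin{proof}
The mean of its path marginal is dominated by a multiple of the law of the rescaled walk with a uniformly distributed starting point. Donsker's theorem and compactness of $\K$ give tightness.

Take $F=f(\kappa,p_{t_0},\dots,p_{t_j})$, where $s=t_0<\dots<t_j=t$ and $f$ is continuous with compact support. Define $Y^{N,\eta}_t$ by replacing $W_i$ with $1$ in all generations $i>n_0$ within $\eta N$ of some $Nt_l$. This is a conditional expectation of $Y^N_t$, so
\[
\E\big[(Y^N_t(F)-Y^{N,\eta}_t(F))^2\big]=\E[Y^N_t(F)^2]-\E[Y^{N,\eta}_t(F)^2].
\]
Expand the right side as a sum over pairs of paths. Bound $u_{n_0}$ by $CZ_{n_0}$, and bound $|F|$ by a compactly supported function of $p_t$. After time reversal, Lemma~\ref{le:pairs}(a) applied to each strip bounds the result by $C\eta\log(1/\eta)$.

The variable $Y^{N,\eta}_t(F)$ is the integral of a deterministic function against
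\[
X^N_s\otimes\bigotimes_{l=1}^j\cZ^N_{t_{l-1}+\eta,\,t_l-\eta}.
\]
This function is obtained from $f$ by convolution with random walk kernels across the strips. By the local limit theorem it converges uniformly to a continuous function, and it has uniform Gaussian tails. A first moment bound allows us to replace it by a fixed continuous function of compact support, with arbitrarily small error. Hence $Y^{N,\eta}_t(F)$ is macroscopic, and so is $Y^N_t(F)$.
\end{proof}

\subsection{Competition}

The functional $A^u$ depends on the density in single demes. We will replace it by a non-local functional. The following estimate makes this possible, because it only requires the two functionals to be close in the supremum norm along paths.

\begin{lemma}[Stability]\label{le:stab}
Let $B_{n_0}=0$, and for $i>n_0$ let $B_i\ge0$ depend on the path and the events up to generation $i-1$. Put
\[
v_i(x)=Y_i(e^{-B_i};p_i=x),\qquad \mathsf e_i=1\wedge\max_{n_0\le j\le i}|A^v_j-B_j| .
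\]
Then, for $n=Nt$ and $0\le\varphi\in C_c(\R^2)$,
\[
\E\,Y^N_t\big(|e^{-A^u_n}-e^{-B_n}|\,\varphi(p_t)\big)\le C\sup_x\Q_x[\mathsf e_n]^{1/4},
\]
where $C$ does not depend on $B$.
\end{lemma}

\begin{proof}
Put $E_i=e^{A^v_i-B_i}$. The difference $u_{i+1}-v_{i+1}$ is obtained by applying $e^{r/N}W_{i+1}P$ to
\[
\frac{u_i}{1+au_i}-Y_i(e^{-B_{i+1}};p_i=\cdot\,)=\frac{u_i-v_i}{(1+au_i)(1+av_i)}+Y_i\big(e^{-A^v_{i+1}}(E_i-E_{i+1});p_i=\cdot\,\big).
\]
We iterate this linear recursion from $u_{n_0}=v_{n_0}$ and obtain
\[
u_m(x)-v_m(x)=Y_m\Big(e^{-A^v_m}\sum_{i=n_0}^{m-1}(E_i-E_{i+1})\,e^{A^u_{i+1}-A^u_m};\ p_m=x\Big).
\]
The weights $e^{A^u_{i+1}-A^u_m}$ lie in $[0,1]$ and are non-decreasing in $i$. By Abel summation, the integrand is bounded in absolute value by
\[
\max_je^{-A^v_m}|E_j-E_m|=\max_j\big|e^{-(A^v_m-A^v_j)-B_j}-e^{-B_m}\big|\le2\mathsf e_m .
\]
Thus $|u_m-v_m|(x)\le2Y_m(\mathsf e_m;p_m=x)$.

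Next, $|e^{-A^u_n}-e^{-B_n}|\le\mathsf e_n+a\sum_{i<n}|u_i-v_i|(p_i)$. Let $\varphi_i=e^{r(n-i)/N}P^{n-i}[\varphi(\cdot/\sqrt N)]$. Averaging over the events after generation $i$ gives
\begin{align*}
\E\,Y_n\big(|u_i-v_i|(p_i)\,\varphi_n(p_n)\big)&=\E\sum_xY_i(p_i=x)\,|u_i-v_i|(x)\,\varphi_i(x)\\
&\le C\,\E\sum_xZ_i(x)\,Y_i(\mathsf e_i;p_i=x)\,\varphi_i(x)
=C\,\E\,Y_n\big(\mathsf e_iZ_i(p_i)\,\varphi_n(p_n)\big).
\end{align*}
The quantity in the lemma is therefore at most $C\,\E\,Y^N_t(\mathsf e_n(1+A^*)\varphi(p_t))$, with the sum defining $A^*$ stopped at $n$. We conclude with \eqref{eq:holder}, Lemma~\ref{le:spine} and $\|\mathsf e_n(1+A^*)\|_{4/3}\le\|\mathsf e_n\|_4\|1+A^*\|_2$.
\end{proof}

\begin{prop}\label{pr:H}
The sequence $H^N_t$ is macroscopic.
\end{prop}

\begin{proof}
Tightness follows from $H_t^N\le Y_t^N$. Divide $[s,t]$ into intervals of a small length $\delta$, and put $n_l=N(s+l\delta)$ and $n=Nt$. Choose $0\le k\in C_c(\R^2)$ with $\|k-k_\delta\|_1+\|k-k_\delta\|_2\le\delta^2$. Define $B$, and with it the field $v$ of Lemma~\ref{le:stab}, recursively by
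\[
B_i=\sum_{l:\,n_{l+1}\le i}b_l,\qquad b_l=\frac cN\sum_yk\Big(\frac{p_{n_l}-y}{\sqrt N}\Big)v_{n_l}(y).
\]
After rescaling, $e^{-B_{n_l}}Y_{n_l}$ is a continuous function of $Y_{n_l}$ and of the measures $v_{n_0},\dots,v_{n_{l-1}}$. Its endpoint marginal is $v_{n_l}$. By induction and Lemma~\ref{le:Y}, $e^{-B_n}Y^N_t$ is macroscopic. By Lemma~\ref{le:stab}, it remains to prove
\begin{equation}\label{eq:err}
\limsup_N\sup_x\Q_x[\mathsf e_n]\le C\delta^{1/4}.
\end{equation}

Put $\Delta_l=\sum_{n_l\le i<n_{l+1}}av_i(p_i)$. Let $\bar\Delta_l$ be its conditional expectation under $\Q_x$, given the path and the events up to $n_l$. Since $0\le y-\log(1+y)\le y^2$ for $y\ge0$,
\[
\mathsf e_n\le\sum_l\Delta_l^2+\max_l\Delta_l+\max_j\Big|\sum_{l<j}(\Delta_l-\bar\Delta_l)\Big|+\sum_l|\bar\Delta_l-b_l| .
\]
As $v_i\le CZ_i$, Lemma~\ref{le:spine} gives $\sum_l\Q_x[\Delta_l^2]\le C\delta^{1/2}$. Together with Doob's inequality, this bounds the means of the first three terms by $C\delta^{1/4}$.

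For $n_l\le i<n_{l+1}$, the field $v_i$ evolves linearly from $v_{n_l}$. Hence, by \eqref{eq:Khat},
\[
\bar\Delta_l=(1+O(\delta))\,\frac cN\sum_y\hat K_{N\delta}(p_{n_l}-y)\,v_{n_l}(y),
\]
where the factor $1+O(\delta)$ accounts for the growth rate. By \eqref{eq:transport} and \eqref{eq:second}, we have $\Q_x[Z_{n_l}(p_{n_l}-z)]\le2(1+K_{TN}(z))$. Therefore
\[
\Q_x|\bar\Delta_l-b_l|\le C\delta\,\Q_x[\Delta_l]+\frac CN\sum_z\big|\hat K_{N\delta}(z)-k(z/\sqrt N)\big|\big(1+K_{TN}(z)\big).
\]
By Lemma~\ref{le:second} and the Cauchy--Schwarz inequality, the last term is at most $C\delta^2$ for large $N$. The sum over $l$ is thus at most $C\delta$, which proves \eqref{eq:err}.
\end{proof}

\section{Genealogy and duality}\label{sec:gen}

\subsection{Lookdown construction}

Let $\mathcal F$ be generated by all events and by the populations up to generation $n_0$. The lattice model satisfies
\begin{equation}\label{eq:dualN}
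\E\Big[\prod_iX^N_{t_i}(f_i)\,\Big|\,\mathcal F\Big]=\int\prod_if_i(\xi^i_{t_i},\kappa^i)\,dG^N_{\mathbf t}.
\end{equation}
To see this, write the type distribution of each deme in the last generation as $(1-\bar z)\tilde\nu/\tilde u+\bar z\delta_\kappa$. Expand the product, integrate out the parental types, and expand $\tilde\nu$ over the four neighbours. This is one backward step of the lineages, and \eqref{eq:dualN} follows by induction.

We build the lineages from independent paths, using the lookdown rule of \cite{DK99}. Give individual $j$ its own type and path $(\kappa^j,p^j)$ according to $H^N_{t_j}$, with independent marks in every generation after $n_0$. When several lineages in one deme are marked, they all continue along the path of the one with the lowest index. By the Markov property of a single lineage, this produces $G^N_{\mathbf t}$.

Let $\tau^*_{ij}$ be the largest rescaled time at which $p^i$ and $p^j$ are in the same deme and both marked. Here and below, the maximum of an empty set of times is $-1$. Lineage $j$ leaves its own path at time
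\begin{equation}\label{eq:look}
d_j=\max\{\tau^*_{ij}:\ i<j,\ \tau^*_{ij}>d_i\}.
\end{equation}
If $d_j\ne-1$, it then follows lineage $\iota(j)$, the least index attaining the maximum. For $i<j$ we have $\mathsf m_{ij}=d_j\wedge\mathsf m_{i,\iota(j)}$, where $\mathsf m$ is symmetric and $\mathsf m_{ii}=\infty$. If $d_j=-1$, then $\mathsf m_{ij}=-1$.

These rules define the \emph{lookdown map} on the closed set of configurations $((\kappa^j,p^j),(\tau^*_{ij}))$ in which each $\tau^*_{ij}$ is either $-1$ or a time at which $p^i=p^j$. For $\eps\ge0$, let $\tau_\eps(p,p')$ be the largest time at which both paths are defined and $|p-p'|\le\eps$.

\begin{lemma}\label{le:cont}
Consider a configuration with $\tau^*_{ij}=\tau_0(p^i,p^j)$ for all $i<j$. There, the lookdown map is continuous and agrees with merging on first contact.
\end{lemma}

\begin{proof}
Take configurations, indexed by $N$, that converge to the given one. The constant sequence is allowed. Assume that the claim holds for the first $j-1$ lineages $\xi^i$, including convergence of the times $d_i$. In particular, two of these lineages that meet have the same type and coincide at all earlier times. Let $d$ be the largest time at which $p^j$ meets one of them.

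In every configuration with $d_j\ne-1$, the path $p^j$ meets lineage $\iota(j)$ at time $d_j$. Hence $\limsup d_j^N\le d$. This settles the case $d=-1$, since $-1$ is isolated.

If $d\ne-1$, take the least $i$ with $\xi^i_d=p^j_d$. Minimality forces $d_i<d$. Thus $p^i_d=p^j_d$ and $\tau_0(p^i,p^j)\ge d>d_i$. So $i$ is eventually admissible in \eqref{eq:look}, and $\liminf d_j^N\ge d$.

Along any subsequence on which $\iota(j)$ is constant, $\xi^{\iota(j)}_d=p^j_d$. All lower lineages through this point have the same type and the same past. Therefore the type, the lineage and the merger times of individual $j$ converge to those given by merging on first contact.
\end{proof}

\subsection{Merging on first contact}\label{ssec:conv}

We always have $\tau^*\le\tau_0\le\tau_\eps$. The next lemma says that lineages which come close merge almost at once.

\begin{lemma}\label{le:contact}
Let $t,t'\in(s,T]$, $\eta>0$ and $0\le\varphi\in C_c(\R^2)$. Integrating also over the marks,
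\[
\lim_{\eps\downarrow0}\limsup_N\ \E\,(H^N_t\otimes H^N_{t'})\big(\varphi(p_t)\varphi(p'_{t'});\ \tau_\eps-\tau^*>\eta\big)=0 .
\]
\end{lemma}

\begin{proof}
Bound $H^N$ by $Y^N$ and $u_{n_0}$ by $CZ_{n_0}$, which extends both paths back to generation $0$. Let $n=N(t\wedge t')$, and let $D_m$ be the difference of the paths in generation $n-m$. Before the growth factors are taken into account, $D$ is the difference walk. Its starting measure has bounded total mass, uniform Gaussian tails and mass at most $C/N$ per site.

Let $\zeta$ be the first $m$ with $|D_m|\le2\eps\sqrt N$, and fix a small $\eta'<\eta$. On the event in the lemma, $\zeta\le n-n_0$, and there is no joint mark at the backward times in $[\zeta,\zeta+\eta'N]\setminus I$, where $I=[n-n_0,n-n_0+\eta'N]$. There is no meeting before $\zeta$.

Now fix the paths and average over events and marks. By \eqref{eq:nomerge}, the weight of the event is at most
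\[
\one_{\zeta\le n}\,\w'([\zeta,\zeta+\eta'N])\,\w((\zeta+\eta'N,\zeta+TN])+\big(\w([0,n])-\w([0,n]\setminus I)\big).
\]
The second term pays for discarding the factors in $I$. By Lemma~\ref{le:pairs}(a), it contributes at most $C\eta'\log(1/\eta')$. By the strong Markov property and Lemma~\ref{le:pairs}(b), the first term contributes at most $C_{\eta'}$ times the mass of $\{\zeta\le n\}$. This mass vanishes as $N\to\infty$ and then $\eps\downarrow0$, because planar Brownian motion does not hit points. Finally let $\eta'\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:limit} and~\ref{th:gen}]
Let $M^N$ be the measure $H^N_{t_1}\otimes\dots\otimes H^N_{t_k}$, extended by the times $(\tau^*_{ij})$. It is tight. The average $\bar\tau_\eps=\eps^{-1}\int_0^\eps\tau_e\,de$ is a Lipschitz function of the two paths. It lies between $\tau_0$ and $\tau_\eps$, and decreases to $\tau_0$ as $\eps\downarrow0$.

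Take a test function that is Lipschitz in the times. By Lemma~\ref{le:contact} and tightness of the remaining factors, replacing each $\tau^*_{ij}$ with $\bar\tau_\eps(p^i,p^j)$ changes its integral by an amount that vanishes in probability as $N\to\infty$ and then $\eps\downarrow0$. By Proposition~\ref{pr:H}, $M^N$ is therefore macroscopic. Its limit is $H_{t_1}\otimes\dots\otimes H_{t_k}$, extended by the times $\tau_0(p^i,p^j)$. By Lemma~\ref{le:cont}, $G^N_{\mathbf t}$ is macroscopic with limit $G_{\mathbf t}$.

Let $\Psi^N=\Psi(X^N_{t_1}(f_1),\dots,X^N_{t_k}(f_k))$, with $\Psi$ bounded and continuous. The arguments are bounded by tight $\mathcal F$-measurable variables of the form $U^N_{t_i}(\varphi)$. On the event that these are at most a given constant, $\Psi$ can be approximated uniformly by polynomials. Hence \eqref{eq:dualN} shows that $\E[\Psi^N\mid\mathcal F]$ is macroscopic.

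For $s=0$, this proves the joint convergence of $X^N$, $H^N$ and $G^N$. To obtain \eqref{eq:dual}, multiply \eqref{eq:dualN} by a bounded continuous function of $H^N$ that vanishes when some $U^N_{t_i}(\varphi)$ is large, and pass to the limit.

The argument uses $(\Pi_N)$ only through $\E W=1$, \eqref{eq:crit}, \eqref{eq:alpha} and Theorem~\ref{th:csz}. These persist if we interlace two critical sequences with the same $\theta$, together with two approximations of $X_0$. So the limit depends only on $\theta,r,c$ and $X_0$.

We now know that $X^N_s$ converges for every $s$, so all of the above applies with $s>0$. Given $\eps>0$, choose a bounded continuous $\Phi$ with
\[
\limsup_N\E\big|\E[\Psi^N\mid\mathcal F]-\Phi(X^N_s,\cZ^N)\big|\le\eps,
\]
and put $\bar\Phi(\mu)=\E\Phi(\mu,\cZ)$. Let $\Theta$ be a continuous function of finitely many values of $X$ up to time $s$, with $|\Theta|\le1$. The flows in $\Phi$ are independent of the past, so in the limit $|\E[\Theta(\Psi-\bar\Phi(X_s))]|\le\eps$. Thus $\E[\Psi\mid X_v,\,v\le s]$ is an $L^1$ limit of functions of $X_s$, and $X$ is Markov.
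\end{proof}

\subsection{Segregation and absence of dust}

From now on $s=0$. Pairs that have not merged are spread out, whereas the population is singular. We play these two facts against each other.

\begin{proof}[Proof of Theorem~\ref{th:dust}]
1. In a joint subsequential limit we have $U_t\le C\cZ_t$, so $U_t$ is singular by Theorem~\ref{th:csz}(c). With $n=Nt$,
\[
\E U^N_t(\varphi)=e^{rt}\,\frac2N\sum_xu_0(x)\,\Q_x\big[e^{-A^u_n}\varphi(p_n/\sqrt N)\big].
\]
Since $A^u_n\le CA^*$ is bounded in $L^2(\Q_x)$, this stays bounded away from zero if $\varphi\ge0$ equals $1$ on a large ball. The variables $U^N_t(\varphi)$ are bounded in $L^2$, so $\E U_t(\varphi)>0$.

We make two observations for the remaining parts. First, for $0\le v<t$ and $0\le\psi\in C_c(\R^4)$,
\begin{equation}\label{eq:spread}
\E\,(H_t\otimes H_t)\big(\psi(p_t,p'_t);\ \tau_0<v\big)\le C_{t-v}\int\psi\,d\Leb .
\end{equation}
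Indeed, \eqref{eq:nomerge} and Lemma~\ref{le:pairs}(b) give the corresponding bound on the lattice for the event $\{\tau^*<v\}$, uniformly in the two sampling positions. This event is open, so the bound passes to the limit of $M^N$.

Second, a random measure $\mu\le U_t$ with $\E[\mu\otimes\mu]\le C\,\Leb$ vanishes almost surely. Indeed, the functions $x\mapsto\mu(B(x,\eps))/(\pi\eps^2)$ have bounded second moments. By Fatou's lemma, their $L^2$ norms on any ball are a.s.\ bounded along a sequence $\eps\downarrow0$. So $\mu$ is absolutely continuous. By part 1 it is also singular.

2. Let $f_1,f_2\in C(\K,[0,1])$ satisfy $f_1f_2=0$, and put $\mu_i(dx)=\int_\K f_i(\kappa)X_t(dx,d\kappa)$. Merged lineages have the same type. Thus \eqref{eq:dual} and \eqref{eq:spread} with $v=0$ give $\E[\mu_1\otimes\mu_2]\le C\,\Leb$, and so $\mu_1\wedge\mu_2=0$ almost surely. Countably many such pairs suffice to separate any two points of $\K$. Hence the conditional type distribution at $x$ is a Dirac mass for $U_t$-almost every $x$.

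3. Let $x_j$ be the position of individual $j$, and let $\chi_j$ indicate that it is a singleton. The measures $G_{t,\dots,t}$ are symmetric, as limits of symmetric measures. So $(x_j,\chi_j)_{j\ge1}$ is exchangeable given $H$. By de Finetti's theorem,
\[
\mu=U_t(\varphi)\lim_{k\to\infty}\frac1k\sum_{j\le k}\chi_j\delta_{x_j}
\]
exists, and $\mu\le U_t$. We set $\mu=0$ if $U_t(\varphi)=0$. Moreover,
\[
\E[(\mu\otimes\mu)(\psi)]=\E\big[U_t(\varphi)^2\chi_1\chi_2\,\psi(x_1,x_2)\big].
\]
If $\chi_1\chi_2=1$, then $\tau_0(p^1,p^2)=\mathsf m_{12}<v$. By \eqref{eq:spread} we obtain $\mu=0$. Therefore $\E[U_t(\varphi)\chi_j]=0$ for every $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:ibd}]
1. Take $u_0\equiv1$ and $n=Nt$. The factor $e^{2rt}$ cancels in the ratio, so let $r=0$. By \eqref{eq:second} and Lemma~\ref{le:second}, the mean density of all pairs tends to $1+k_t(x-y)$.

For lattice separation $z\neq0$, the mean density of pairs that do not merge lies between $\rP_z(L([1,n])=0)$ and $\rE_z\w'([1,n])$. Both bounds tend to $1$ when $z/\sqrt N$ has a non-zero limit. For the first this is because Brownian motion does not hit points, and for the second it follows from Lemma~\ref{le:pairs}(c). The same lemma shows that the density is uniformly bounded. The set $\{\mathsf m_{12}=-1\}$ is open and closed, and Theorem~\ref{th:csz}(b) gives uniform integrability. So the limiting mean density of pairs that do not merge is $1$.

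2. Pairs that merge must meet. Their mean density at separation $z$ is therefore at most
\[
C\big(\rE_z\w([0,n])-1\big)+C\,\rP_z(L([0,n])\ge1).
\]
The second term vanishes locally in $L^1$, as above. The first is increasing in $\sigma^2$. By Lemma~\ref{le:second}, its integral is asymptotically at most $C\|k_t\|_1$ for every value of $\theta$, with $C$ independent of $\theta$. This tends to zero as $\theta\to-\infty$.
\end{proof}

\section{Regulation and equilibrium}\label{sec:eq}

Let $c>0$. For fixed events, \eqref{eq:u} shows that $u_n(x)$ is an increasing concave function of the initial densities which vanishes at zero. It is also increasing in $r$.

\subsection{Bounded density}

\begin{lemma}\label{le:down}
There are $\delta,\mu>0$ such that the solution with $u_0\equiv\mu$ satisfies $\E u_{N\delta}(x)\le e^{-\delta}\mu$ for large $N$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\mu$. Put $\ell=N\delta$, $\Q=\Q_0$ and $v_i=\mu e^{ri/N}Z_i$, and define
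\[
S=a\sum_{i<\ell}u_i(p_i),\qquad \Delta=a\sum_{i<\ell}v_i(p_i).
\]
Then $A^u_\ell\le S\le\Delta$ and $e^{-A^u_\ell}\le(1+S)^{-1}\le1-S+S^2$. Also $(v_i-u_i)(x)\le Y_i(A^u_i;p_i=x)$. Two applications of \eqref{eq:transport} give
\[
\Q[(v_i-u_i)(p_i)]=\E[Z_i(x)(v_i-u_i)(x)]\le\Q[v_i(p_i)A^u_i],
\]
so that $\Q[S]\ge\Q[\Delta]-\Q[\Delta^2]$. Consequently
\[
\E u_\ell(x)=\mu e^{r\delta}\,\Q[e^{-A^u_\ell}]\le\mu e^{r\delta}\big(1-\Q[\Delta]+2\Q[\Delta^2]\big).
\]
We have $\Q[Z_i(p_i)]=\E[Z_i(x)^2]\ge V_{i-1}$. By Lemma~\ref{le:second}, $\Q[\Delta]\ge\mu\delta/(C\log(1/\delta))$. By Lemma~\ref{le:spine}, $\Q[\Delta^2]\le C\mu^2\delta^{3/2}$. With $\mu=\delta^{-1/4}$, the bracket is at most
\[
1-\frac{\delta^{3/4}}{C\log(1/\delta)}+C\delta .
\]
This is smaller than $e^{-(|r|+1)\delta}$ when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eq}, parts 1 and 2]
By Theorem~\ref{th:limit} we may fix one critical sequence, and approximate $U_0$ by its averages over lattice cells.

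Suppose that $\sup_x\E u_n(x)\le\lambda\mu$ with $\lambda\ge1$. Later events are independent of $u_n$. Jensen's inequality, concavity and Lemma~\ref{le:down} give $\sup_x\E u_{n+N\delta}(x)\le e^{-\delta}\lambda\mu$. Hence, after a macroscopic time that does not depend on $N$, the mean density stays below $\bar u=\mu e^{|r|\delta}$. Fatou's lemma proves part 1.

Fix $s_j\ge0$ and $0\le\varphi_j\in C_c(\R^2)$, and put $\mathcal L_t(U_0)=\E\exp(-\sum_jU_{t+s_j}(\varphi_j))$. Its lattice version is a decreasing convex function of the initial densities. Applying Jensen's inequality at a late time $t'$ gives $\mathcal L_{t'+t}(U_0)\ge\mathcal L_t(\bar u\,\Leb)$ for all $t\ge0$. Thus
\[
\liminf_{t\to\infty}\mathcal L_t(U_0)\ge\sup_t\mathcal L_t(\bar u\,\Leb).
\]
If $U_0\ge\bar u\,\Leb$, then $\mathcal L_t(U_0)\le\mathcal L_t(\bar u\,\Leb)$, so $\mathcal L_t(U_0)$ converges to this supremum. Part 1 gives tightness, and convergence follows. The limit is stationary in time by construction. It inherits translation invariance from the constant initial condition.
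\end{proof}

\subsection{Persistence}

We use a block construction on a short time scale $\delta$, on which the noise is weak. Mass alone does not control the next block, because it may be too concentrated. We therefore keep track of an energy as well.

Let $\ell$ and $L$ be $N\delta$ and $\sqrt{N\delta}$, rounded down to even integers. Put $B_j=\LL_0\cap((jL,0)+[-L,L]^2)$ and $\mathsf G=\sum_{m=1}^\ell q_{2m}$. For $f:\LL_0\to[0,\infty)$, define
\[
|f|=\frac1\ell\sum_xf(x),\qquad \|f\|^2=\frac1{\ell^2}\sum_{x,y}f(x)f(y)\,\mathsf G(x-y).
\]
Given $M,\eta>0$, call $f$ \emph{$j$-good} if it is supported in $B_j$ and satisfies $|f|=\eta$ and $\|f\|^2\le M\eta^2$. By the central limit theorem, there is an absolute constant $b\in(0,1)$ such that a walk from any point of $B_j$ is in each of $B_{j\pm1}$ after $\ell$ steps with probability at least $4b$. Fix an absolute integer $R$ such that this walk leaves the square $Q_j=(jL,0)+[-RL,RL]^2$ within $\ell$ steps with probability at most $b$.

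\begin{lemma}\label{le:block}
Let $\eps>0$. For every large $M$ there is $\delta>0$, not depending on $c$, such that the following holds with $r=\delta^{-1}\log(2/b)$, for all small $\eta$ and all large $N$. Let $u$ solve \eqref{eq:u} from a $j$-good profile $f$, with all mass outside $Q_j$ removed. Then, with probability at least $1-\eps$, $u_\ell$ dominates a $(j-1)$-good profile and a $(j+1)$-good profile.
\end{lemma}

\begin{proof}
Let $y_i$ be the solution from $f$ with $r=c=0$, and let $y_i'$ be the same solution with mass outside $Q_j$ removed. Put $\hat u_i=e^{-ri/N}u_i$, so that $\hat u_i\le y'_i\le y_i$.

\emph{Mass.} The mean of $|y'_\ell\one_{B_{j\pm1}}|$ is at least $3b\eta$. By \eqref{eq:K}, its variance is at most
\[
\ell^{-2}\sum_{x,y}f(x)f(y)K_\ell(x-y)\le\sigma^2V_\ell\,\|f\|^2\le2\upsilon(\delta)M\eta^2 .
\]

\emph{Energy.} We have
\[
\E\|y_\ell\|^2=\ell^{-2}\sum_{x,y}f(x)f(y)\,\rE_{x-y}\big[\w([1,\ell])\,L((\ell,2\ell])\big].
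\]
Expand $\w$ and put $z=x-y$. The empty selected set contributes at most $\sum_{\ell<m\le2\ell}g_m\le1$. The sets with first element $m$ contribute $q_{2m}(z)O_m$, where
\[
O_m=\sigma^2\,\rE_0\big[\w([1,\ell-m])\,L((\ell-m,2\ell-m])\big].
\]
Decomposing $V_{3\ell}$ at the first selected time after $\ell-m$ shows that $O_mV_\ell\le V_{3\ell}-V_{\ell-m}$. We use Lemma~\ref{le:second} and the fact that $\upsilon$ is slowly varying at zero. As $N\to\infty$ and then $\delta\downarrow0$, we obtain $\max_{m\le\ell/2}O_m=o(1)$ and $\max_{m\le\ell}O_m\le2$. Since $\sum_{\ell/2<m\le\ell}g_m\le1$,
\[
\E\|y_\ell\|^2\le(3+o(1)M)\,\eta^2 .
\]

\emph{Competition.} In generation $i$, competition removes at most $ae^{r\delta}y_i(x)^2$ from $\hat u_i(x)$. By \eqref{eq:K}, \eqref{eq:Khat} and $\mathsf G(0)\ge1/4$, we have $\hat K_\ell\le C\mathsf G$. Hence
\[
\E|y'_\ell-\hat u_\ell|\le\frac{ce^{r\delta}}{N\ell}\sum_{x,y}f(x)f(y)\hat K_\ell(x-y)\le C\,cM\eta^2 .
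\]

Take $M$ large, then $\delta$ small, and then $\eta$ small. By the inequalities of Chebyshev and Markov, with probability at least $1-\eps$ we have
\[
|\hat u_\ell\one_{B_{j\pm1}}|\ge b\eta\qquad\text{and}\qquad\|y_\ell\|^2\le b^2M\eta^2 .
\]
Normalise $\hat u_\ell\one_{B_{j\pm1}}$ to have mass $\eta$. The resulting profiles are at most $\hat u_\ell/b$, so they are good. They are dominated by $u_\ell$, because $e^{r\ell/N}\ge1/b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eq}, part 3]
We use the following fact about oriented site percolation \cite[Theorem 4.1]{Dur95}. There is $\eps>0$, depending only on $R$, such that the cluster of a given site is infinite with probability at least $19/20$, provided that any $k$ sites at mutual distances greater than $2R$ are all closed with probability at most $\eps^k$.

Apply Lemma~\ref{le:block} with this $\eps$, and let $r_0$ be the growth rate given there. By monotonicity it suffices to treat $r=r_0$, starting from an arbitrary constant density $\bar u>0$. For large $M$ and small $\eta$, the uniform profile of mass $\eta$ on $B_j$ is $j$-good and lies below $\bar u$.

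Consider the sites $(j,l)$ with $l\ge0$ and $j+l$ even. All sites of level $0$ are \emph{occupied} and carry the uniform profile. In general, an occupied site carries a $j$-good profile below $u_{l\ell}$. It is \emph{open} if the event of Lemma~\ref{le:block} occurs for this profile in the next $\ell$ generations. In that case it passes good profiles to $(j\pm1,l+1)$, which become occupied, and the left parent has priority. Unoccupied sites are declared open.

Given the past, each site is closed with probability at most $\eps$. Sites of one level that are more than $2R$ apart are conditionally independent. The percolation estimate therefore applies, and it applies equally to the field reversed in time and extended by open sites. With probability at least $19/20$, the site $(0,2l)$ is joined to level $0$ by open sites, and then it is occupied. Thus, for each $l$ and all large $N$,
\[
\PP\big(U^N_{2l\delta}([-\sqrt\delta,\sqrt\delta]^2)\ge\eta\delta\big)\ge19/20 .
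\]
This event is closed in the vague topology. Letting $N\to\infty$ and then $l\to\infty$ shows that $\PP(U^*_0\ne0)\ge19/20$.
\end{proof}

\end{document}
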